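\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[british]{babel}
\usepackage[T1]{fontenc}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\EL}{\mathcal L}
\newcommand{\St}{\mathcal T}
\newcommand{\Nn}{\mathcal N}
\newcommand{\dx}{\,\mathrm dx}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}

\numberwithin{equation}{section}
\newtheorem{assumption}{Assumption}[section]
\newtheorem{theorem}[assumption]{Theorem}
\newtheorem{lemma}[assumption]{Lemma}
\newtheorem{proposition}[assumption]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[assumption]{Definition}
\newtheorem{remark}[assumption]{Remark}

\title{Stationary anisotropic harmonic maps: failure of small-energy
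regularity, singular sets of positive measure, and loss of compactness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study critical points of the energy
$\frac12\int\sum c_{\alpha i}|\partial_\alpha u^i|^2$, with constant positive
weights, among maps from a $d$-dimensional domain into a closed submanifold
of Euclidean space. For equal weights, stationary points are smooth outside
a set of vanishing $(d-2)$-dimensional measure. We show that this theorem
has no anisotropic counterpart in any dimension $d\ge4$. For every
$\Lambda>7+4\sqrt3$ we construct weights in $\{1,\Lambda\}$, a smooth target,
and a stationary map of arbitrarily small energy which is discontinuous on a
set of almost full Lebesgue measure. The map is a strong $H^1$ limit of
smooth critical points. The small-energy estimate also fails for smooth
solutions, and a weak limit of smooth solutions need not solve the
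Euler--Lagrange equation. All examples are built from one periodic solution
concentrated along a line. A Liouville theorem shows that $7+4\sqrt3$ is the
exact threshold for the existence of such a solution.
\end{abstract}

\section{Introduction}\label{sec:intro}

Ordered media such as liquid crystals and ferromagnets are described by maps
into a manifold, with an energy that is quadratic in the gradient; see, for
example, \cite{Hardt}. The simplest choice is the Dirichlet energy, whose
critical points are the harmonic maps. In general, however, different
components of the order parameter respond differently to variations in a
given direction, and no change of coordinates makes the energy isotropic.

The regularity theory of harmonic maps rests on the monotonicity of the
scaled energy $r^{2-d}\int_{B_r}|\nabla u|^2$. It holds for stationary maps,
which are critical under variations of both the values and the domain
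\cite{Price}. Schoen \cite{Schoen} proved that a smooth harmonic map of small
scaled energy satisfies an interior gradient bound, and that weak limits of
smooth harmonic maps are weak solutions. The associated concentration was
analysed by Lin \cite{Lin}. Following H\'elein's two-dimensional theorem
\cite{Helein}, Evans \cite{Evans} and Bethuel \cite{Bethuel} showed that a
stationary harmonic map is smooth outside a closed $\mathcal H^{d-2}$-null
set; see also \cite{RiviereStruwe}. Stationarity cannot be omitted, since
Rivi\`ere \cite{Riviere} constructed everywhere discontinuous weakly harmonic
maps. Irregular weak solutions of other variational systems are given in
\cite{Frehse,MuellerSverak}.

For anisotropic energies, minimisers remain partially regular
\cite{GiaquintaGiusti,HKL,Luckhaus}, because comparison arguments can replace
monotonicity. Stationary points are much less understood. Their regularity is
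a basic question for anisotropic variational problems
\cite{DDKT,GuerraTione}, and recent results show that a monotonicity formula
is not always needed. For surface energies, where such a formula essentially
characterises the area \cite{Allard}, an anisotropic Michael--Simon inequality
and an Allard-type theorem were obtained in \cite{FiresterTsiamis,DFT}.
Small-energy regularity for stationary solutions of the Liouville equation
was proved in \cite{FWWW} through a compactness theorem for quadratic
stresses. To our knowledge, it has remained open whether the theorems of
Schoen, Evans, and Bethuel extend to anisotropic quadratic energies.

We answer this question in the negative in every dimension $d\ge4$. We
consider the simplest anisotropic energies, in which each squared partial
derivative of each component carries a constant weight, equal to $1$ or to
$\Lambda$. For every $\Lambda>7+4\sqrt3$ there is a smooth closed target
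admitting a stationary map which is discontinuous on a set of positive
Lebesgue measure; see Theorem~\ref{thm:main}.

Our construction prescribes the map first and the coefficients afterwards.
This order goes back to the counterexamples of De Giorgi \cite{DeGiorgi} and
Giusti and Miranda \cite{GiustiMiranda}; see also \cite{MooneySavin}. If the
map is an embedding, the normal part of its Euler--Lagrange equation can be
satisfied by choosing the normal derivatives of the target metrics. The
tangential part is the classical conservation law for the stress tensor
\cite{BairdEells}. The theorem of Nash \cite{Nash} then turns variable metrics
into constant weights.

The obstacle is to produce a divergence-free stress from positive definite
metrics. We show that in four dimensions a pure tension $\tau\otimes\tau$
along the main diagonal has such a representation when $\Lambda>7+4\sqrt3$;
see Lemma~\ref{lem:tension}. A tension which is constant along parallel lines
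is divergence free whatever its transverse profile, so a large amount of it
restores positivity without changing the equation. This gives a smooth
solution concentrated along a line, whose scaled energy tends to zero at
large scales. Derrick's scaling argument \cite{Derrick} excludes such a
solution for the Dirichlet energy. Here the mixed derivatives along and
across the line evade that argument, much as Lifshitz invariants do in chiral
magnets \cite{Bogdanov}.

We further show that the smooth solutions are not weakly closed within the
class of weak solutions; see Theorem~\ref{thm:weak}. The proof arranges the
concentrated solutions in a lattice at the critical scaling of Cioranescu and
Murat \cite{CioranescuMurat}. Finally, Proposition~\ref{prop:liouville} shows
that periodic solutions of this kind do not exist for
$\Lambda\le7+4\sqrt3$.

Section~\ref{sec:structure} introduces the energies, the choice of weights,
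the tools for modifying the target, and the notion of a stationary map.
Section~\ref{sec:main} opens with the main theorem and proves it by
constructing and superposing the concentrated solutions.
Section~\ref{sec:weak} treats weak limits and the critical ratio of the
weights.

\section{Variational structure and choice of anisotropy}
\label{sec:structure}

\subsection{Variational formulation}

Let $\Omega\subset\R^d$ be open, let $\Nn\subset\R^N$ be a smooth compact
submanifold without boundary, and let $c_{\alpha i}\in[1,\Lambda]$ be
constants. With $C_i=\operatorname{diag}(c_{1i},\dots,c_{di})$, the energy of
$u:\Omega\to\Nn$ is
\begin{equation}
 E(u;\Omega)=\int_\Omega e(u)\dx,\qquad
 e(u)=\frac12\sum_{i=1}^N C_i\nabla u^i\cdot\nabla u^i
     =\frac12\sum_{\alpha,i}c_{\alpha i}|\partial_\alpha u^i|^2 .
 \label{eq:energy}
\end{equation}
Its stress tensor is
\begin{equation}
 T(u)=e(u)I-\sum_{i=1}^N\nabla u^i\otimes C_i\nabla u^i .
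 \label{eq:stress}
\end{equation}
Here $a\otimes b=ab^\top$, and the divergence of a matrix is taken row by
row. We write $B^d$ for the open unit ball of $\R^d$.

\subsection{Four-dimensional weights and uniaxial tension}

\begin{assumption}[Strength of the anisotropy]\label{ass:Lambda}
Except in Subsection~\ref{sec:threshold}, we assume
\[
 \Lambda>\Lambda_*:=7+4\sqrt3,\qquad\text{equivalently}\qquad
 \kappa:=\frac{\Lambda-1}{\Lambda+1}>\frac{\sqrt3}{2}.
\]
\end{assumption}

The index $S$ runs over the six two-element subsets of $\{1,2,3,4\}$. Let
$J_S$ be the diagonal matrix with entries $+1$ on $S$ and $-1$ elsewhere, and
set
\[
 B_S=\tfrac16(I+\kappa J_S)=\operatorname{diag}(b_{S1},\dots,b_{S4}),
 \qquad \tau=\tfrac12(1,1,1,1).
\]
Then $\sum_SB_S=I$, and the two eigenvalues of $B_S$ have ratio $\Lambda$.

A \emph{system} on an open set $U\subset\R^m$ is a sextuple $h=(h_S)$ of
smooth fields of symmetric bilinear forms. It is \emph{positive} if every
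$h_S$ is a Riemannian metric. For a smooth map $v$ from an open subset of
$\R^4$ into $U$, the energy density and the Euler--Lagrange expression are
\begin{align*}
 e_h(v)&=\frac12\sum_{S,\alpha}b_{S\alpha}\,
        h_S(v)\partial_\alpha v\cdot\partial_\alpha v,\\
 \EL_h(v)_j&=\sum_{S,\alpha}b_{S\alpha}
 \Bigl[-\partial_\alpha\bigl(h_S(v)\partial_\alpha v\bigr)_j
 +\tfrac12(\partial_jh_S)(v)\partial_\alpha v\cdot\partial_\alpha v\Bigr].
\end{align*}
The expression $\EL_h(v)$ is linear in $h$ and transforms as a covector under
changes of target coordinates. It commutes with translations of the domain,
and $\EL_h(v(\lambda\,\cdot))=\lambda^2\EL_h(v)(\lambda\,\cdot)$. The
\emph{Euclidean system} $\bar h=(I,\dots,I)$ gives
$\EL_{\bar h}(v)=-\Delta v$.

For a sextuple $A=(A_S)$ of symmetric $4\times4$ matrices, put
\[
 \Pi(A)=\sum_SA_SB_S,\qquad
 \St(A)=\tfrac12\bigl(\tr\Pi(A)\bigr)I-\Pi(A).
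\]
We denote by $v^*h$ the sextuple with entries
$h_S(v)\partial_\beta v\cdot\partial_\alpha v$.

\begin{lemma}[Stress identity]\label{lem:noether}
For every system $h$ and every smooth $v$,
\begin{equation}
 \EL_h(v)\cdot\partial_\beta v=\bigl(\diver\St(v^*h)\bigr)_\beta,
 \qquad\beta=1,\dots,4.
 \label{eq:noether}
\end{equation}
In particular, if $A$ is a system on an open subset of $\R^4$, then
\begin{equation}
 \EL_A(\mathrm{id})=\diver\St(A).
 \label{eq:identity}
\end{equation}
\end{lemma}

\begin{proof}
We have $\St(v^*h)_{\beta\alpha}=e_h(v)\delta_{\alpha\beta}
-\sum_Sb_{S\alpha}h_S(v)\partial_\alpha v\cdot\partial_\beta v$. Apply
$\partial_\alpha$ and sum over $\alpha$. The terms
$h_S(v)\partial_\alpha v\cdot\partial_\alpha\partial_\beta v$ cancel, and the
remaining terms give \eqref{eq:noether}.
\end{proof}

\begin{lemma}[Representation of a pure tension]\label{lem:tension}
The linear map $\St$ is onto $\R^{4\times4}$, and $\St(I,\dots,I)=I$. Under
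Assumption~\ref{ass:Lambda} there are positive definite matrices $H_S$ with
\begin{equation}
 \St(H)=\tau\otimes\tau .
 \label{eq:tension}
\end{equation}
\end{lemma}

\begin{proof}
In four dimensions, $M\mapsto\frac12(\tr M)I-M$ is an involution which fixes
$I$. Since $\Pi(A,\dots,A)=A$, we obtain $\St(I,\dots,I)=I$, and the range of
$\Pi$ contains all symmetric matrices. If $\alpha\in S$ and $\beta\notin S$,
the antisymmetric part of
$(e_\alpha\otimes e_\beta+e_\beta\otimes e_\alpha)B_S$ is a non-zero multiple
of $e_\alpha\otimes e_\beta-e_\beta\otimes e_\alpha$. Hence $\Pi$ and $\St$
are onto.

Put $\nu_S=J_S\tau$, so that $J_S\nu_S=\tau$. The six vectors $\nu_S$ are the
members of an orthonormal basis of $\tau^\perp$ and their negatives. Thus
\[
 \sum_S\nu_S=0,\qquad \sum_S\nu_S\otimes\nu_S=2(I-\tau\otimes\tau).
\]
For $p_S=\tau-\sqrt3\,\nu_S$ we have
$6B_Sp_S=(1-\sqrt3\kappa)\tau+(\kappa-\sqrt3)\nu_S$, and therefore
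\[
 \sum_S(p_S\otimes p_S)B_S
 =(1-\sqrt3\kappa)\,\tau\otimes\tau
 +\Bigl(1-\frac{\kappa}{\sqrt3}\Bigr)(I-\tau\otimes\tau).
\]
The number $\gamma=2\kappa/\sqrt3-1$ is positive by
Assumption~\ref{ass:Lambda}. Adding $\gamma I$ to the last matrix gives
\[
 \frac{\kappa}{\sqrt3}(I-2\tau\otimes\tau)
 =(1+\gamma)\bigl(\tfrac12I-\tau\otimes\tau\bigr).
\]
Consequently, the positive definite matrices
$H_S=(1+\gamma)^{-1}(p_S\otimes p_S+\gamma I)$ satisfy
$\Pi(H)=\frac12I-\tau\otimes\tau$. This matrix has trace one, and
\eqref{eq:tension} follows.
\end{proof}

We fix a linear right inverse $\mathcal A$ of $\St$.

\subsection{Auxiliary tools}\label{sec:tools}

We use two classical results. By Nash's theorem \cite{Nash}, every smooth
closed Riemannian manifold has a smooth isometric embedding into some
Euclidean space. By Bogovski\u\i's construction \cite[Section~III.3]{Galdi},
for every ball $B\subset\R^3$ the divergence has a linear right inverse which
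maps mean-zero functions in $C_c^\infty(B)$ to $C_c^\infty(B;\R^3)$ and is
bounded from $H^j$ to $H^{j+1}$ for every integer $j\ge0$.

We write $x=x'+t\tau$ with $x'\in\tau^\perp$, and identify $\tau^\perp$
isometrically with $\R^3$. The derivatives $\partial_\alpha$ always refer to
the original coordinates of $\R^4$. Set
\[
 Y=\R^4/(2\pi\Z\tau),\qquad Y_a=\{x\in Y:|x'|<a\}.
\]
Maps on $Y$ are also regarded as periodic maps on $\R^4$.

\begin{lemma}[Correction along an embedded map]\label{lem:correction}
Let $\Phi=\Phi(y,n)$ be a diffeomorphism from $Y\times\R^2$ onto an open
subset of $\R^6$, and let $W=\Phi(\cdot,0)$. Let
$\zeta\in C_c^\infty(\R^2)$ equal one near the origin. Let $A_S(y)$ be
symmetric $4\times4$ matrices and $\ell(y)\in\R^2$, all smooth and compactly
supported in $Y$. Given a system $h$ on $\R^6$, define
\begin{equation}
 h'_S=h_S+\Phi_*\Bigl[\zeta(n)\bigl(A_S(y)+(\ell(y)\cdot n)I\bigr)
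 \mathrm dy\cdot\mathrm dy\Bigr],
 \label{eq:correction}
\end{equation}
where the second term is extended by zero. Then, in the coordinates $(y,n)$,
\begin{equation}
 \EL_{h'}(W)=\EL_h(W)+\bigl(\diver\St(A)\bigr)\cdot\mathrm dy
 +2\ell\cdot\mathrm dn .
 \label{eq:corrected}
\end{equation}
\end{lemma}

\begin{proof}
In these coordinates $W(x)=(x,0)$. Near $n=0$, the additional energy density
of a map $(y,n)$ is
\[
 e_A(y)+\tfrac12(\ell(y)\cdot n)|\nabla y|^2 .
\]
The first term does not involve $n$ and contributes $\diver\St(A)$ to the
$y$-equation by \eqref{eq:identity}. The second vanishes identically when
$n=0$, so it does not contribute to the $y$-equation. Its derivative with
respect to $n$ is $\frac12|\nabla y|^2\ell=2\ell$.
\end{proof}

The next lemma converts a sequence of equations with smooth source terms into
a single equation without a source. The position $x$ and a constant label are
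added to the components of the map.

\begin{lemma}[Removal of smooth sources]\label{lem:sources}
Let $h^k$ and $h$ be positive systems on $\R^6$, and let
$v_k\in C^\infty(\R^4;\R^6)$ be uniformly bounded. Set
\begin{equation}
 F_k=\EL_{h^k}(v_k),\qquad
 (Q_k)_\beta=2\tau_\beta\,\partial_t(F_k\cdot v_k)-\partial_\beta F_k\cdot v_k .
 \label{eq:Q}
\end{equation}
Assume that $h^k\to h$, $F_k\to F$, and $Q_k\to Q$ in $C^\infty_{\rm loc}$.
Then, after passing to a subsequence and relabelling, there is one positive
system $\widetilde h$ on a ball in $\R^{11}$ such that the maps
\[
 w_k(x)=\bigl(v_k(x),x,2^{-k}\bigr),\qquad x\in B^4,
\]
take values in a fixed compact subset of that ball and satisfy
$\EL_{\widetilde h}(w_k)=0$. Moreover, for $w(x)=(0,x,0)$, the first six
components of $\EL_{\widetilde h}(w)$ equal $-F$.
\end{lemma}

\begin{proof}
Fix a ball about the origin of $\R^{11}$ which compactly contains the ranges
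of all $w_k$. Let $\sigma_k$ be the matrix field with first column
$-\int_0^{x_1}Q_k(s,x_2,x_3,x_4)\,\mathrm ds$ and with all other columns
zero. Then $A^k=\mathcal A(\sigma_k)$ converges in $C^\infty_{\rm loc}$ and
$\diver\St(A^k)=-Q_k$. For $(z,X)\in\R^6\times\R^4$, put
\[
 \widehat h^k_S(z,X)=h^k_S(z)\oplus
 \bigl(RI+A^k_S(X)-2(F_k(X)\cdot z)\,\tau\otimes\tau\bigr).
\]
These systems converge in $C^\infty_{\rm loc}$ to a system $\widehat h$. For
a sufficiently large constant $R$, they and their limit are positive on the
projection of the fixed ball to $\R^{10}$. The energy density is
\begin{equation}
 e_{h^k}(z)+\frac R2|\nabla X|^2+e_{A^k}(X)
 -(F_k(X)\cdot z)\,|\nabla(\tau\cdot X)|^2 .
 \label{eq:extended}
\end{equation}
At $(z,X)=(v_k,x)$ we have $\nabla(\tau\cdot X)=\tau$. The $z$-component of
the Euler--Lagrange expression is therefore $\EL_{h^k}(v_k)-F_k=0$. In the
$X$-component, the second term of \eqref{eq:extended} contributes zero, the
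third contributes $-Q_k$ by \eqref{eq:identity}, and the fourth contributes
$Q_k$. Thus $(v_k,x)$ is critical for $\widehat h^k$.

Pass to a subsequence with
$\lVert\widehat h^k-\widehat h\rVert_{C^k}\le2^{-k^2-k}$ on the projected
ball. Choose $\vartheta\in C_c^\infty((\frac34,\frac54);[0,1])$ equal to one
near $1$, and set
\[
 \widetilde h_S(z,X,s)=\Bigl[\widehat h_S
 +\sum_{k\ge1}\vartheta(2^ks)\bigl(\widehat h^k_S-\widehat h_S\bigr)\Bigr]
 \oplus\mathrm ds^2 .
\]
For $k\ge j$, the $C^j$ norm of the $k$th summand is at most
$C_j2^{kj-k^2-k}$, so $\widetilde h$ is smooth. The cut-offs have disjoint
supports. Hence the bracket is a convex combination of positive forms and is
positive. Near $s=2^{-k}$ it equals $\widehat h^k_S$ and does not depend on
$s$, which gives $\EL_{\widetilde h}(w_k)=0$. At $s=0$ it equals
$\widehat h_S$. The last assertion follows from the limiting form of
\eqref{eq:extended} and from $\EL_h(0)=0$.
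\end{proof}

\subsection{Stationary maps}

Let $P(z)$ denote the orthogonal projection of $\R^N$ onto $T_z\Nn$.

\begin{definition}[Critical and stationary maps]\label{def:stationary}
A map $u\in H^1_{\rm loc}(\Omega;\Nn)$ is \emph{critical} for
\eqref{eq:energy} if
\begin{equation}
 \sum_{i=1}^N\int_\Omega
 C_i\nabla u^i\cdot\nabla\bigl(P(u)\varphi\bigr)^i\dx=0
 \qquad\text{for every }\varphi\in C_c^\infty(\Omega;\R^N).
 \label{eq:outer}
\end{equation}
It is \emph{stationary} if, in addition,
\begin{equation}
 \int_\Omega T(u):\nabla\xi\dx=0
 \qquad\text{for every }\xi\in C_c^\infty(\Omega;\R^d).
 \label{eq:inner}
\end{equation}
We say that $u$ is \emph{discontinuous} at $x$ if its essential oscillation
on $B_r(x)$ does not tend to zero with $r$.
\end{definition}

A smooth critical map is stationary, since
$(\diver T(u))_\beta=-\sum_i\diver(C_i\nabla u^i)\,\partial_\beta u^i$ and
$\partial_\beta u$ is tangent to $\Nn$. Both \eqref{eq:outer} and
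\eqref{eq:inner} are preserved under strong $H^1$ convergence.

\begin{lemma}[Realisation with constant weights]\label{lem:nash}
Let $d\ge4$, let $h$ be a positive system on an open set $U\subset\R^m$, and
let $K\subset U$ be compact. Regard $\R^m$ as a chart of the sphere
$\mathbb S^m$. There are a smooth embedding $\iota:\mathbb S^m\to\R^N$ and
weights $c_{\alpha i}\in\{1,\Lambda\}$ with the following property. A smooth
map $v:\Omega\to K$, $\Omega\subset\R^4$, satisfies $\EL_h(v)=0$ if and only
if $\iota\circ v$, extended constantly to $\Omega\times\R^{d-4}$, is critical
for \eqref{eq:energy} with $\Nn=\iota(\mathbb S^m)$.
\end{lemma}

\begin{proof}
By a partition of unity, choose metrics on $\mathbb S^m$ which agree with the
$h_S$ near $K$. Let $\iota_S$ be isometric embeddings for these six metrics,
and put $\iota=(\iota_S)_S$. If $i$ is a component of $\iota_S$, set
$c_{\alpha i}=\Lambda$ for $\alpha\in S$ and $c_{\alpha i}=1$ for all other
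$\alpha\le d$. For maps of four variables with values near $K$,
\[
 e(\iota\circ v)=\frac{6}{1-\kappa}\,e_h(v).
\]
The two Euler--Lagrange equations are therefore equivalent. The remaining
variables do not contribute to the equation of a map which is independent of
them.
\end{proof}

\section{Failure of small-energy and partial regularity}\label{sec:main}

\begin{theorem}[Counterexamples to regularity]\label{thm:main}
Let $d\ge4$ and $\Lambda>7+4\sqrt3$.
\begin{enumerate}
\item[(i)] There are weights $c_{\alpha i}\in\{1,\Lambda\}$, a target $\Nn$
diffeomorphic to $\mathbb S^6$, and a smooth critical map $u:\R^d\to\Nn$ with
$\nabla u(0)\ne0$ and
\[
 E(u;B_R)\le CR^{d-3}\qquad\text{for all }R>0 .
\]
In particular, the smooth critical maps $u_k(x)=u(kx)$ satisfy
$E(u_k;B^d)\to0$ and $|\nabla u_k(0)|\to\infty$.

\item[(ii)] There are weights $c_{\alpha i}\in\{1,\Lambda\}$ and a target
$\Nn$ diffeomorphic to $\mathbb S^{11}$ such that, for every $\eps>0$, there
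is a stationary map $u:B^d\to\Nn$ with
\[
 E(u;B^d)<\eps,\qquad
 \bigl|\{x\in B^d:u\text{ is discontinuous at }x\}\bigr|>(1-\eps)|B^d| .
\]
The map $u$ is the strong limit in $W^{1,p}(B^d)$, for every $p<3$, of smooth
critical maps into $\Nn$.
\end{enumerate}
\end{theorem}

\paragraph{Proof strategy.}
The argument has three steps.
\begin{enumerate}
\item Subsection~\ref{sec:profile} defines an explicit embedding
$V:Y\to\R^6$ which is harmonic outside a tube and decays away from it.
Subsection~\ref{sec:soliton} uses the tension of Lemma~\ref{lem:tension} to
make $V$ an exact solution for a positive system.
\item Subsection~\ref{sec:superposition} places rescaled copies of $V$ in
disjoint tubes which accumulate on a set of positive measure. The errors
caused by cutting off their tails add up to a smooth source.
\item Subsection~\ref{sec:limit} removes the source by
Lemma~\ref{lem:sources} and passes to the limit.
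\end{enumerate}

\subsection{A periodic profile and adapted coordinates}\label{sec:profile}

Let $\varrho:\R^3\to(0,\infty)$ be smooth and radial, with $\varrho(x')=|x'|$
for $|x'|\ge1$. Write points of $\R^6$ as
$z=(z_0,z_1,z_2)\in\R\times\R^3\times\mathbb C$, and define
\begin{equation}
 V(x)=\Bigl(\frac1\varrho,\ \frac{x'}{\varrho^3},\
 \frac{e^{-\varrho}}{\varrho}\,e^{\mathrm it}\Bigr),
 \qquad\varrho=\varrho(x').
 \label{eq:V}
\end{equation}
This map is harmonic for $|x'|>1$. Moreover, $\partial_tV\ne0$ everywhere and
\begin{equation}
 |V|\le C(1+|x'|)^{-1},\qquad|\nabla V|\le C(1+|x'|)^{-2}.
 \label{eq:decay}
\end{equation}
For $y\in Y$ and $n\in\R^2$, set
\[
 \Phi(y,n)=\bigl(e^{n_1}V_0(y),\ e^{3n_1}V_1(y),\ e^{n_2}V_2(y)\bigr).
\]
Then $\Phi(\cdot,0)=V$, and $\Phi$ is a diffeomorphism onto
$\mathcal O=\{z_0>0,\ z_2\ne0\}$. Indeed, $y=z_1/z_0^3+(\arg z_2)\tau$, after
which $n_1$ and $n_2$ are determined smoothly by $z_0$ and $|z_2|$.
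Translating $y$ by $\theta\tau$ corresponds to the rotation
$z_2\mapsto e^{\mathrm i\theta}z_2$.

\subsection{An exact solution concentrated along a line}\label{sec:soliton}

\begin{proposition}[Line solution]\label{prop:soliton}
There are a cut-off $\zeta$ as in Lemma~\ref{lem:correction} and a positive
system $h$ on $\R^6$ such that
\[
 \EL_h(V)=0\qquad\text{on }\R^4 .
\]
The system is invariant under rotations of $z_2$ and is Euclidean outside
$\mathcal K_2$, where $\mathcal K_a:=\Phi(\overline{Y_a}\times\supp\zeta)$.
\end{proposition}

\begin{proof}
In the coordinates $(y,n)$, write
\[
 \EL_{\bar h}(V)=f\cdot\mathrm dy+m\cdot\mathrm dn,\qquad
 f_\beta=-\Delta V\cdot\partial_\beta V,\qquad
 m_j=-\Delta V\cdot\partial_{n_j}\Phi(\cdot,0).
\]
The functions $f$ and $m$ are smooth, independent of $t$, and supported in
$\{|x'|\le1\}$. We have $f\cdot\tau=-\Delta V\cdot\partial_tV=0$, because
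$\Delta V_2$ is a real multiple of $V_2$ whereas
$\partial_tV=(0,0,\mathrm iV_2)$. An orthogonal transformation of $x'$ acts on
$V$ by an isometry of $\R^6$. Hence $f$ is an $O(3)$-equivariant vector field
on $\R^3$. It is therefore radial and curl free, and
\[
 f=\nabla\phi
\]
for a smooth function $\phi=\phi(x')$ supported in $\{|x'|\le1\}$.

Choose a smooth function $\psi=\psi(x')\ge0$ supported in $\{|x'|<2\}$ and
equal to one on $\{|x'|\le1\}$. With $H_S$ from Lemma~\ref{lem:tension}, set
\[
 A_S=\lambda\psi H_S-\phi I,\qquad\ell=-\tfrac12m .
\]
Since each $H_S$ is positive definite, we can fix $\lambda$ so large that
every $A_S$ is positive semidefinite. By Lemma~\ref{lem:tension},
\[
 \diver\St(A)=\diver(\lambda\psi\,\tau\otimes\tau-\phi I)
 =\lambda(\partial_t\psi)\tau-\nabla\phi=-f .
\]
Let $h$ be obtained from $\bar h$ by \eqref{eq:correction}. Then
\eqref{eq:corrected} gives $\EL_h(V)=0$.

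It remains to choose $\zeta$. On the compact set
$\overline{Y_2}\times\{|n|\le1\}$ we have
$|\mathrm dy|^2\le C_0\Phi^*|\mathrm dz|^2$. Take $0\le\zeta\le1$ supported in
$\{|n|\le\rho\}$, where $\rho\le1$ and
$C_0\rho\norm{\ell}_{L^\infty}\le\frac12$. Then $h_S\ge\frac12|\mathrm dz|^2$.
The rotation invariance holds because $A$ and $\ell$ do not depend on $t$.
\end{proof}

We keep $h$ and $\zeta$ fixed from now on. Since $\mathcal K_2$ is a compact
subset of $\mathcal O$ and $0\notin\mathcal O$, the system $h$ is Euclidean on
a ball about the origin. Furthermore,
\begin{equation}
 \operatorname{dist}\bigl(\mathcal K_a,V(Y\setminus Y_b)\bigr)>0
 \qquad\text{for }a<b,
 \label{eq:separation}
\end{equation}
because $\Phi$ is injective and $V(Y\setminus Y_b)\cup\{0\}$ is compact.

\subsection{Superposition in disjoint tubes}\label{sec:superposition}

\begin{proposition}[Accumulation on a prescribed set]\label{prop:sum}
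Let $D\subset\R^3$ be non-empty, compact, and nowhere dense. There are
uniformly bounded maps $v_k\in C^\infty(\R^4;\R^6)$ which satisfy the
hypotheses of Lemma~\ref{lem:sources} with $h^k=h$ and converge in
$W^{1,p}(B^4)$ for every $p<3$. Their limit $v$ is smooth on $\{x'\notin D\}$
and discontinuous at every point of $\{x'\in D\}$.
\end{proposition}

\begin{proof}
As $D$ is nowhere dense, for every integer $l\ge1$ there is a finite subset
of $\R^3\setminus D$ within Hausdorff distance $1/l$ of $D$. Enumerate the
union of these sets, without repetition, as $\{a_j\}_{j\ge1}$. Its set of
accumulation points is exactly $D$. Each $a_j$ is thus isolated, and we may
choose radii $r_j\to0$ such that the closed balls $\overline B_{r_j}(a_j)$
are disjoint from each other and from $D$. Let
$\chi_j\in C_c^\infty(B_{r_j}(a_j);[0,1])$ equal one on $B_{r_j/2}(a_j)$. For
$\delta_j>0$, set
\[
 v^j(x)=\chi_j(x')\,V\Bigl(\frac{x-a_j}{\delta_j}\Bigr),\qquad
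 F^j=\EL_h(v^j),
\]
and define $Q^j$ from $F^j$ and $v^j$ as in \eqref{eq:Q}.

Fix $j$ and let $\delta_j\to0$. By Proposition~\ref{prop:soliton}, $F^j$ and
$Q^j$ are supported in the shell $\{r_j/2\le|x'-a_j|\le r_j\}$. On this shell,
with $r=|x'-a_j|$ and $\delta_j\le r_j/2$,
\[
 V\Bigl(\frac{x-a_j}{\delta_j}\Bigr)
 =\Bigl(\frac{\delta_j}{r},\ \frac{\delta_j^2(x'-a_j)}{r^3},\
 \frac{\delta_j}{r}\,e^{-r/\delta_j}e^{\mathrm it/\delta_j}\Bigr).
\]
This map tends to zero uniformly together with all its derivatives. For small
$\delta_j$, the values of $v^j$ on the shell lie in the ball where $h$ is
Euclidean, so $F^j=-\Delta v^j$ there. Hence $F^j$ and $Q^j$ tend to zero in
every $C^l(\R^4)$. For $2\le p<3$, the decay \eqref{eq:decay} gives
\[
 \int_{B^4}\Bigl|\nabla\Bigl[V\Bigl(\frac{x-a_j}{\delta_j}\Bigr)\Bigr]\Bigr|^p\dx
 \le C_p\,\delta_j^{3-p}.
\]
Together with dominated convergence for the undifferentiated terms, this
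shows that $v^j\to0$ in $W^{1,p}(B^4)$. We may therefore fix $\delta_j$ such
that
\[
 \lVert F^j\rVert_{C^j(\R^4)}+\lVert Q^j\rVert_{C^j(\R^4)}
 +\lVert v^j\rVert_{W^{1,3-1/j}(B^4)}\le2^{-j}.
\]

Set $v_k=\sum_{j\le k}v^j$. The summands have disjoint supports, so
$|v_k|\le\sup|V|$, $F_k=\sum_{j\le k}F^j$, and $Q_k=\sum_{j\le k}Q^j$. All the
asserted convergences follow. The sum $v=\sum_jv^j$ is locally finite, and
hence smooth, on $\{x'\notin D\}$. If $x'\in D$, every neighbourhood of $x'$
contains one of the balls $B_{r_j}(a_j)$. The first component of $v$ is
independent of $t$. It exceeds $1/(2\varrho(0))$ near the centre of this ball
and vanishes near its boundary. Thus $v$ is discontinuous at $x$.
\end{proof}

\subsection{Passage to the limit and proof of the main theorem}
\label{sec:limit}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For (i), apply Lemma~\ref{lem:nash} to $h$ and $K=V(Y)\cup\{0\}$, and take
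$u=\iota\circ V$. This map is smooth and critical, and $\nabla u(0)\ne0$. By
\eqref{eq:decay},
\[
 E(u;B_R)\le CR^{d-3}\int_{\R^3}(1+|x'|)^{-4}\dx'\le CR^{d-3}.
\]
Consequently, $E(u_k;B^d)=k^{2-d}E(u;B_k)\le C/k$.

For (ii), choose a compact nowhere dense set $D\subset B^3$ of positive
measure. Apply Proposition~\ref{prop:sum}, then Lemma~\ref{lem:sources}, and
finally Lemma~\ref{lem:nash} with $m=11$. We obtain one target, one set of
weights, and smooth critical maps $\iota\circ w_k$ on $B^d$. They converge in
$W^{1,p}(B^d)$, for every $p<3$, to
\[
 \widetilde u(x)=\iota\bigl(v(\bar x),\bar x,0\bigr),\qquad
 \bar x=(x_1,\dots,x_4).
\]
As a strong $H^1$ limit of smooth critical maps, $\widetilde u$ is
stationary. Since $\iota$ is an embedding, $\widetilde u$ is discontinuous at
every point of $Z=\{x\in B^d:\bar x'\in D\}$, and $|Z|>0$.

Let $x_0\in Z$ be a density point of $Z$ and a Lebesgue point of
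$e(\widetilde u)$. For small $r$, the map $u(x)=\widetilde u(x_0+rx)$ is
stationary on $B^d$ and is approximated by the rescaled smooth solutions.
Its energy is $r^{2-d}E(\widetilde u;B_r(x_0))=O(r^2)$, and the proportion of
$B^d$ on which it is discontinuous tends to one as $r\to0$. This proves (ii).
\end{proof}

\begin{remark}[Unconstrained functionals]
If the Nash embedding is omitted and $\widetilde h$ is extended to be
Euclidean outside a large ball, the same proof gives a bounded stationary
point of an unconstrained functional
$\int a^{\alpha\beta}_{ij}(w)\partial_\alpha w^i\partial_\beta w^j$,
$w:B^4\to\R^{11}$, which is discontinuous on a set of positive measure. The
coefficients are smooth, bounded, and uniformly positive definite. Thus
minimality cannot be replaced by stationarity in the partial regularity
theory of \cite{GiaquintaGiusti}.
\end{remark}

\section{Loss of weak compactness and the critical anisotropy}
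\label{sec:weak}

The first component of $V$ behaves like a Newtonian potential, so each line
acts as a source for the surrounding field. A lattice of lines with bounded
total energy retains a non-zero source in the limit.

\begin{theorem}[Weak limits need not be critical]\label{thm:weak}
Let $d\ge4$ and $\Lambda>7+4\sqrt3$. There are weights
$c_{\alpha i}\in\{1,\Lambda\}$, a target $\Nn$ diffeomorphic to
$\mathbb S^{11}$, and smooth critical maps $u_k:B^d\to\Nn$ which converge
weakly in $H^1(B^d)$ to a smooth map that is not critical.
\end{theorem}

\subsection{Periodic arrays of line solutions}

\begin{lemma}[Lattice solutions]\label{lem:lattice}
Let $F=(-4\pi,0,0)\in\R\times\R^3\times\mathbb C$ and $P_L=[-L/2,L/2]^3$. For
all large $L$ there are a positive system $h^L$ on $\R^6$ and a smooth map
$W_L:Y\to\R^6$, which is $L\Z^3$-periodic in $x'$, such that
\begin{equation}
 \EL_{h^L}(W_L)=L^{-3}F .
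 \label{eq:lattice}
\end{equation}
The first component of $W_L$ is independent of $t$. Moreover, $h^L\to h$ in
$C^\infty$ as $L\to\infty$, and
\begin{equation}
 |W_L-V|\le CL^{-1},\qquad|\nabla(W_L-V)|\le CL^{-2}
 \qquad\text{for }x'\in P_L .
 \label{eq:close}
\end{equation}
\end{lemma}

\begin{proof}
Let $\Gamma$ be a $\Z^3$-periodic solution of
$-\Delta\Gamma=4\pi(\sum_{a\in\Z^3}\delta_a-1)$. Then $\Gamma(x')-1/|x'|$ is
smooth near $P_1$. Put $\Gamma_L(x')=L^{-1}\Gamma(x'/L)$ and
\[
 U_L(x)=\Bigl(\Gamma_L(x'),\ -\nabla\Gamma_L(x'),\
 e^{\mathrm it}\sum_{a\in L\Z^3}\frac{e^{-|x'-a|}}{|x'-a|}\Bigr).
\]
Away from the lattice lines, $-\Delta U_L=L^{-3}F$. For $x'\in P_L$, let
$\eta_L$ be the difference between $U_L$ and the expression \eqref{eq:V} with
$\varrho$ replaced by $|x'|$. It extends smoothly across $x'=0$ and satisfies
\[
 |\eta_L|\le CL^{-1},\qquad|\nabla^j\eta_L|\le C_jL^{-2}\quad(j\ge1).
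\]
Define $W_L=V+\eta_L$ on the cell $\{x'\in P_L\}$ and extend it periodically.
On the cell, $W_L=U_L$ for $|x'|\ge1$. Hence the extension is smooth, and
\eqref{eq:close} holds.

On the cell, consider the residual
\[
 \mathcal R_L=\EL_h(W_L)-L^{-3}F .
\]
By \eqref{eq:separation}, for large $L$ the values of $W_L$ on
$\{|x'|\ge3\}$ stay away from $\mathcal K_2$. Thus $\mathcal R_L$ is supported
in $\overline{Y_3}$. It tends to zero in $C^\infty$, since $\EL_h(V)=0$.
Define $f_L$ by $(f_L)_\beta=\mathcal R_L\cdot\partial_\beta W_L$. Translation
in $t$ acts on $W_L$ by a rotation of $z_2$, which preserves $h$ and $F$.
Therefore $f_L$ is independent of $t$. By \eqref{eq:noether},
\[
 f_L=\diver\bigl(\St(W_L^*h)-L^{-3}(F\cdot W_L)I\bigr).
\]
The matrix field is periodic, so $f_L$ has mean zero. Applying the
Bogovski\u\i{} operator on $\{|x'|<4\}$ to each component, we obtain matrix
fields $\sigma_L(x')$, supported in this ball, with
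\[
 \diver\sigma_L=-f_L,\qquad\sigma_L\to0\quad\text{in }C^\infty .
\]

We next adapt the coordinates to $W_L$. Fix
$\chi\in C_c^\infty(Y_6\times\R^2)$ equal to one on
$\overline{Y_5}\times\{0\}$, and set
\[
 \Phi_L(y,n)=\Phi(y,n)+\chi(y,n)\eta_L(y).
\]
The map $\Phi_L\circ\Phi^{-1}$ differs from the identity only on a fixed
compact subset of $\mathcal O$ and tends to the identity in $C^\infty$. For
large $L$, $\Phi_L$ is therefore a diffeomorphism onto $\mathcal O$, with
$\Phi_L(\cdot,0)=W_L$ on $Y_5$. In these coordinates,
$\mathcal R_L=f_L\cdot\mathrm dy+m_L\cdot\mathrm dn$, where $m_L$ is supported
in $\overline{Y_3}$ and tends to zero in $C^\infty$.

Let $h^L$ be obtained from $h$ by \eqref{eq:correction}, using $\Phi_L$,
$A=\mathcal A(\sigma_L)$, and $\ell=-\frac12m_L$. Then $h^L\to h$ in
$C^\infty$, so $h^L$ is positive for large $L$. Formula \eqref{eq:corrected}
gives \eqref{eq:lattice} on $Y_5$. The difference $h^L-h$ is supported within
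distance $C/L$ of $\mathcal K_4$. By \eqref{eq:separation} and
\eqref{eq:close}, it vanishes near the values which $W_L$ takes on the rest of
the cell. There $\mathcal R_L=0$, so \eqref{eq:lattice} holds on the whole
cell and, by periodicity, everywhere.
\end{proof}

\subsection{Proof of the loss of compactness}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
Set $v_L(x)=W_L(L^{3/2}x)$. These maps are uniformly bounded, and
$\EL_{h^L}(v_L)=F$ by \eqref{eq:lattice}. Their period in $x'$ is $L^{-1/2}$.
By \eqref{eq:decay} and \eqref{eq:close}, for every fixed $t$ the mean values
of $|\nabla v_L|^2$ and $|v_L|^2$ over a period cell are
\[
 \int_{P_L}|\nabla W_L|^2\dx'\le C
 \qquad\text{and}\qquad
 L^{-3}\int_{P_L}|W_L|^2\dx'\le CL^{-2},
\]
respectively. Hence $v_L\rightharpoonup0$ in $H^1(B^4)$.

The source $F$ is constant and $F\cdot v_L$ is independent of $t$. The field
$Q$ in \eqref{eq:Q} therefore vanishes for every $L$, and
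Lemma~\ref{lem:sources} applies along a sequence $L\to\infty$. It gives a
positive system $\widetilde h$ and smooth solutions $w_k$ which converge
weakly in $H^1(B^4)$ to $w(x)=(0,x,0)$. The first six components of
$\EL_{\widetilde h}(w)$ equal $-F\ne0$. With $\iota$ from
Lemma~\ref{lem:nash}, the critical maps $\iota\circ w_k$ are bounded in
$H^1(B^d)$ and converge in $L^2(B^d)$ to $\iota\circ w$, which is smooth and
not critical.
\end{proof}

\subsection{The critical ratio of the weights}\label{sec:threshold}

The solution in Theorem~\ref{thm:main}(i) is periodic along a subspace of
codimension three and has finite energy per period. The following anisotropic
form of Derrick's argument \cite{Derrick} shows that both hypotheses of the
theorem are necessary for the existence of such a solution.

\begin{proposition}[Liouville theorem]\label{prop:liouville}
Let $\R^d=X'\oplus X''$ be an orthogonal decomposition with $\dim X'=3$. Let
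$\Nn$ be any closed target and $c_{\alpha i}\in[1,\Lambda]$. Suppose that
$u:\R^d\to\Nn$ is stationary, is periodic with respect to a lattice spanning
$X''$, and has finite energy on the quotient. If $d=3$ or
$\Lambda\le7+4\sqrt3$, then $u$ is constant.
\end{proposition}

\begin{proof}
Let $P'$ and $P''$ be the orthogonal projections onto $X'$ and $X''$. By a
partition of unity, \eqref{eq:inner} holds on the quotient. Use
$\xi=\chi(P'x/R)P'x$, where $\chi$ is a cut-off equal to one near the origin,
and let $R\to\infty$. Since the energy is finite, $\int T(u):P'\dx=0$. With
$p_i=\nabla u^i$ and $q_i=(P'+3P'')p_i$, this reads
\begin{equation}
 \sum_i\int C_ip_i\cdot q_i\dx=0 .
 \label{eq:derrick}
\end{equation}
If $d=3$, then $q_i=p_i$ and $u$ is constant.

Suppose that $\Lambda\le\Lambda_*$. Write $C_i=\frac12(\Lambda_*+1)(I+R_i)$,
where $R_i$ is symmetric and has operator norm at most $\sqrt3/2$. A direct
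calculation gives $p_i\cdot q_i\ge0$ and
\[
 (p_i\cdot q_i)^2-\tfrac34|p_i|^2|q_i|^2
 =\tfrac14\bigl(|P'p_i|^2-3|P''p_i|^2\bigr)^2 .
\]
Hence $p_i\cdot q_i\ge\frac{\sqrt3}2|p_i||q_i|\ge-R_ip_i\cdot q_i$. Every
integrand in \eqref{eq:derrick} is thus non-negative, and both inequalities
are equalities almost everywhere. The first equality gives
\begin{equation}
 |P'p_i|^2=3|P''p_i|^2,
 \label{eq:equality}
\end{equation}
and so $|q_i|=\sqrt3|p_i|$. The second then gives $R_ip_i=-\frac12q_i$.
Therefore $\nabla u^i$ lies almost everywhere in the kernel of the symmetric
matrix $G_i=R_i+\frac12P'+\frac32P''$, and $u^i$ is invariant under
translations in the range of $G_i$.

If this range contains a vector outside $X''$, then $\nabla u^i=0$, because
the energy on the quotient is finite. Otherwise the range equals $X''$, since
$G_i$ is positive definite on $X''$. Then $P''p_i=0$, and
\eqref{eq:equality} again yields $\nabla u^i=0$.
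\end{proof}

\section{Summary and Outlook}

We have shown that three basic properties of harmonic maps fail for
anisotropic quadratic energies in dimensions $d\ge4$. Small energy does not
control the gradient of a smooth solution. A stationary map may be
discontinuous on a set of positive measure, even if it is a strong limit of
smooth solutions. A weak limit of smooth solutions need not be a solution.
Constant weights taking only the values $1$ and $\Lambda$ suffice, for any
$\Lambda>7+4\sqrt3$. The common cause is that such energies can carry a pure
tension along a set of codimension three, whose scaled energy vanishes at
large scales.

Some questions are not decided by these results.
Proposition~\ref{prop:liouville} identifies the exact threshold for periodic
solutions concentrated in codimension three, but it is not a regularity
theorem. We make no claim about partial regularity for $d=3$ or for
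$1<\Lambda\le7+4\sqrt3$. Our targets are constructed for the purpose, and it
would be interesting to know whether line solutions occur for round spheres
or other homogeneous targets. The stability of the line solution has not been
examined. Finally, the map in Theorem~\ref{thm:main}(ii) is smooth on a dense
open set. An everywhere discontinuous stationary map would seem to require
inserting new lines inside the cores of the old ones, which the superposition
in disjoint tubes does not provide.

\end{document}
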